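\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\RC}{\mathrm{R}}
\newcommand{\Refl}{\mathsf{Refl}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bff}{\bm{f}}
\newcommand{\bg}{\bm{g}}
\newcommand{\bgam}{\bm{\gamma}}

\title{Polylogarithmic quantum versus linear randomized\\ communication complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two players holding $n$-bit inputs can compute any Boolean function of them by exchanging $n+1$ bits. We study how close to this trivial bound the randomized communication complexity of a function can be, if the function has a quantum protocol of polylogarithmic cost.

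We give an explicit total function which can be computed with two quantum messages of $O(\log^2 n)$ qubits, and for which every randomized protocol needs $\Omega(n)$ bits, regardless of the number of rounds. The best previous lower bounds, for partial or total functions, were of the form $n^{1-\varepsilon}$, and the number of quantum messages grew with $1/\varepsilon$. We also show that there are total functions with quantum cost $O(\varepsilon^{-1}\log^2 n)$ and randomized cost at least $(1-\varepsilon)n$.

Our function asks whether a polynomial shared between the players has a reflection symmetry. The lower bound parallels, for polynomials, a principle of Liu, Mohanty, Schramm, and Yang, who showed that a random spherical cap takes its fair share of any set that is not too small. We prove that a random symmetry constraint takes at least its fair share of any large rectangle.
\end{abstract}

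\section{Introduction}

Communication complexity is one of the few settings in which an exponential quantum advantage can be proved without assumptions. Alice holds $x\in\{0,1\}^n$, Bob holds $y\in\{0,1\}^n$, and they must compute a bit $\Phi(x,y)$ with error probability at most $\frac13$. We write $\RC(\Phi)$ for the number of classical bits that they need, given public randomness and any number of rounds. The function $\Phi$ is \emph{total} if it is defined on all pairs of inputs, and \emph{partial} if the inputs come with a promise.

Raz \cite{Raz99} found a partial function with a quantum protocol of logarithmic cost and with $\RC(\Phi)=n^{\Omega(1)}$. Since $\RC(\Phi)\le n+1$ for every $\Phi$, this leads to a basic extremal question.
\begin{quote}
\emph{Is there a Boolean function with a quantum protocol of cost $\mathrm{polylog}(n)$ for which $\RC(\Phi)=\Omega(n)$?}
\end{quote}
For such a function, a few qubits would accomplish a task for which classical players can do no better, up to a constant factor, than to send an entire input.

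The strongest known bounds miss this by a polynomial factor. For each fixed $\varepsilon>0$, the work of Bansal and Sinha \cite{BS21} and of Sherstov, Storozhenko, and Wu \cite{SSW21} gives a partial function with $\RC(\Phi)=\Omega(n^{1-\varepsilon})$. Le Gall \cite{LG26} recently reached the same exponent with a total function. In each case the number of quantum messages grows as $\varepsilon\to0$. To our knowledge the question above was open even for partial functions and unrestricted quantum interaction.

In this work we answer it affirmatively, with a total function and two quantum messages.

\subsection{Our results}

All of our quantum protocols consist of a message from Alice and a reply from Bob, after which Alice outputs the answer. They use no prior entanglement and no shared randomness. Our main result is the following.

\begin{theorem}\label{thm:main}
For all large $n$ there is an explicit total function $\Phi:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ which has a two-message quantum protocol of cost $O(\log^2 n)$ and satisfies $\RC(\Phi)=\Omega(n)$.
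\end{theorem}

If we give up explicitness, the leading constant can be made optimal as well.

\begin{theorem}\label{thm:sharp}
For all large $n$ and every $\varepsilon\in[n^{-1/2},\frac12]$ there is a total function $\Phi:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ which has a two-message quantum protocol of cost $O(\varepsilon^{-1}\log^2 n)$ and satisfies $\RC(\Phi)\ge(1-\varepsilon)n$.
\end{theorem}

For example, $O(\log^3 n)$ qubits can replace $n-n/\log n$ bits. At the other end of the scale, we recover the best known bound for logarithmic quantum cost, now for a total function and with two messages.

\begin{theorem}\label{thm:log}
For every fixed $\varepsilon\in(0,\frac12)$ and all large $n$ there is an explicit total function on $n$-bit inputs which has a two-message quantum protocol of cost $O(\varepsilon^{-1}\log n)$ and randomized complexity $\Omega(n^{1-\varepsilon})$.
\end{theorem}

We do not know whether Theorem~\ref{thm:main} can be achieved with $O(\log n)$ qubits, or with a single message.

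\paragraph{The hidden reflection problem.}
Let $m$ be a large integer, let $h\le\sqrt m$ be a prime, and let $p$ be the least prime with $p\equiv1\pmod{hm^3}$. Fix $\zeta\in\F_p^\times$ of order $h$. A \emph{reflection} is a matrix in $\mathrm{GL}_2(\F_p)$ which is conjugate to $\mathrm{diag}(\zeta,1)$. The main case is $h=2$ and $\zeta=-1$.

Let $S_j$ be the space of \emph{forms} (homogeneous polynomials) of degree $j$ in $\F_p[X,Y]$. Matrices act on forms by $(F\circ\gamma)(v)=F(\gamma v)$. Put $V=S_m^{16}$, and for $f,g\in V$ put
\[
\ip{f,g}=f_1g_1+\dots+f_{16}g_{16}\in S_{2m}.
\]

\begin{definition}
For $f,g\in V$, we set $\Refl_{m,h}(f,g)=1$ if $\ip{f,g}\circ\gamma=\ip{f,g}$ for some reflection $\gamma$, and $\Refl_{m,h}(f,g)=0$ otherwise.
\end{definition}

\paragraph{Rectangles and random symmetries.}
All three lower bounds come from one sampling estimate. Let $\rho$ denote the uniform measure, and let $\lambda$ be the fraction of $S_{2m}$ fixed by a given reflection. This fraction is the same for all reflections.

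\begin{proposition}\label{prop:sample}
There is a random reflection $\bgam$ such that, for $\bff,\bg$ uniform in $V$ and $\bgam,\bff,\bg$ independent, all sets $A,B\subseteq V$ satisfy
\[
\Pr\big[\bff\in A,\ \bg\in B,\ \ip{\bff,\bg}\circ\bgam=\ip{\bff,\bg}\big]\ \ge\ \lambda\Big(\big(1-\tfrac1m\big)\rho(A)\rho(B)-2p^{-m/(4h)}\Big).
\]
\end{proposition}

\subsection{Prior and related work}

\paragraph{Partial functions.}
After Raz's result, Klartag and Regev \cite{KR11} showed that one quantum message suffices for an exponential advantage. The classical complexity of their problem was recently determined by Wang \cite{Wan26}. It is the square root of the dimension, or roughly the fourth root of the input length. Gavinsky \cite{Gav16} proved a lower bound of $\Omega(\sqrt n)$ for a problem with a hidden cyclic shift, which is the closest relative of our problem that we know.

Larger exponents have come from query complexity. Aaronson and Ambainis \cite{AA15} proposed $k$-fold Forrelation as a candidate for the largest query separation. Tal \cite{Tal20} reached the exponent $\frac23-\varepsilon$, and \cite{BS21,SSW21} reached $1-\varepsilon$. These bounds transfer to communication by lifting \cite{CFK19}. Optimal advantages for search problems, where the output is a string rather than a bit, are studied in \cite{ADGG26}.

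\paragraph{Total functions.}
For a long time only polynomial gaps were known for total functions \cite{BCW98,ABB16}. Gavinsky \cite{Gav26} gave a total function with a two-round quantum protocol of polylogarithmic cost and polynomial randomized complexity. For every fixed $k\ge 2$, Le Gall \cite{LG26} obtained randomized complexity $\widetilde\Omega(n^{1-1/k})$ against $2\lceil k/2\rceil+1$ quantum messages of polylogarithmic length.

\paragraph{Techniques.}
Our sampling estimate is in the spirit of the work of Liu, Mohanty, Schramm, and Yang \cite{LMSY22} on random geometric graphs. They prove that a random cap receives nearly the expected mass from \emph{any} distribution on the sphere, with an error governed by the logarithm of the maximum density. The reason is that such a distribution differs from the uniform one by a small displacement, and a random test is unlikely to line up with a displacement that was fixed in advance. They then pass from one cap to an intersection of many. Our argument has a similar shape over a finite field. Their optimal transport argument is specific to the sphere, so we invoke none of their theorems.

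We use a version of the density-restoring partition from lifting theorems \cite{GLM16,GPW17}, with divisors in place of coordinates. As in \cite{GLM16}, we combine it with the fact that the inner product is a two-source extractor \cite{CG88}. The description of linear functionals on binary forms that we need goes back to Sylvester (see \cite{IK99}). We finish with the corruption bound \cite{BFS86,Razb92}. Unions of subspaces were used as hard communication problems in \cite{CMS19,CGS21}. Theorem~\ref{thm:sharp} also uses a random condenser, analyzed in the usual way through list recovery (see \cite{GUV09}).

On the quantum side, our problem is a hidden subgroup problem in the spirit of Simon \cite{Sim97}. That a logarithmic number of coset states suffices for such problems is due to Ettinger, H{\o}yer, and Knill \cite{EHK04}. The measurement that we use follows Harrow, Lin, and Montanaro \cite{HLM17}.

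\subsection*{Organization of the paper}
Section~\ref{sec:overview} outlines the proofs, and Section~\ref{sec:prelim} collects background. Section~\ref{sec:one} treats a single linear constraint on $\ip{f,g}$. Section~\ref{sec:many} treats all the constraints imposed by a reflection, and proves Proposition~\ref{prop:sample}. The quantum protocol is in Section~\ref{sec:quantum}, and the three theorems are proved in Section~\ref{sec:bounds}. Appendix~\ref{app} contains the proofs omitted from Section~\ref{sec:prelim}.

\section{Technical overview}\label{sec:overview}

In this section we take $h=2$ and write $F=\ip{f,g}$.

\subsection{Moving the birthday bound past the input length}
The players can evaluate $F$ at a point with $O(\log p)$ bits, and with two quantum messages they can do so in superposition. There are at most $p^4$ reflections, so $O(\log p)$ quantum evaluations suffice to test all of them. No promise is needed, because two distinct forms of degree $2m$ disagree at almost every point.

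The natural classical strategy is to evaluate $F$ at many points, in the hope that the reflection exchanges two of them. This takes about $\sqrt p$ evaluations. If the input were a table of values, the strategy would limit the lower bound to roughly the square root of the input length. Our input is a list of $O(m)$ coefficients, and $p>m^3$. Sending the whole input is therefore cheaper than waiting for a collision. We must show that no other classical strategy can exploit the algebraic structure.

\subsection{Intersecting an arbitrary rectangle with a random constraint}
After a short conversation, the inputs are uniform on a rectangle $A\times B$. All that we know about $A$ and $B$ is that they have measure at least $p^{-\kappa}$, for some $\kappa\le m/8$.

\paragraph{Large sets have small defects.}
We split $A$ into pieces. On each piece, $f$ is fixed modulo a form $D$ of degree at most $\kappa$, and its remaining residues are well spread. The roots of $D$ play the role of the displacement in \cite{LMSY22}. Their number is at most the logarithm of the density, and they are chosen before the reflection. A random reflection moves the roots belonging to both players entirely off themselves.

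\paragraph{One constraint.}
The symmetry $F\circ\gamma=F$ is an intersection of linear constraints $\xi(F)=0$. Each functional $\xi$ depends only on the residue of $F$ modulo a certain form $E$, which we call its conductor. If $E$ has degree $r$, and at most half of its roots have been fixed, then $\xi(F)$ has bias at most $p^{-3r}$ on a product of two pieces.

\paragraph{All constraints.}
There are at most $2p^{2r}$ functionals with a conductor of degree $r$, so these biases are summable. It remains to check the condition on the roots. When $r$ is large, there are too few fixed roots to matter. When $r$ is small, we show that the roots of $E$ come in pairs $\{P,\gamma P\}$, and at most one point of each pair has been fixed.

\subsection{Optimizing the constant}
For Theorem~\ref{thm:sharp}, the players hash their inputs to $O(1/\varepsilon)$ instances of length about $\varepsilon n/2$, and compute the OR of the answers. As long as each input retains $\varepsilon n$ bits of entropy, most of these instances are spread out enough for Proposition~\ref{prop:sample} to apply.

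\section{Preliminaries}\label{sec:prelim}

\paragraph{Basic notation.}
Random variables are set in boldface, and logarithms are to base $2$. We write $\rho$ for the uniform probability measure on whichever finite set is under discussion. We put $\chi(a)=e^{2\pi\mathrm{i}a/p}$ for $a\in\F_p$.

The parameters $m,h,p,\zeta$ are as in the introduction, and $m$ exceeds a sufficiently large absolute constant. Linnik's theorem \cite{Lin44} states that the least prime congruent to $1$ modulo $q\ge2$ is at most $q^{O(1)}$. Hence
\[
p-1\ge hm^3\qquad\text{and}\qquad\log p=\Theta(\log m).
\]
We use the Schwartz--Zippel lemma in the following form: a nonzero bivariate polynomial of degree at most $d$ over $\overline{\F}_p$ has at most $dp$ zeros in $\F_p^2$.

\subsection{Binary forms and conductors}
We have $\dim S_j=j+1$ for $j\ge0$, and we set $S_j=\{0\}$ for $j<0$. A nonzero form of degree $j$ has $j$ roots, counted with multiplicity, on the projective line over $\overline{\F}_p$. For a reflection $\gamma$, let
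\[
L_\gamma=\{F\in S_{2m}:F\circ\gamma=F\}.
\]
Diagonalizing $\gamma$ shows that $\dim L_\gamma=\lfloor 2m/h\rfloor+1$. In particular, $\lambda=|L_\gamma|/|S_{2m}|\le p^{-m}$.

\begin{definition}[Conductor]
Let $\xi:S_{2m}\to\F_p$ be linear. A nonzero form $U$ of degree $j\le2m$ \emph{annihilates} $\xi$ if $\xi$ vanishes on $U\cdot S_{2m-j}$. A \emph{conductor} of $\xi$ is an annihilator of least degree. We denote that degree by $r(\xi)$.
\end{definition}

The following classical facts are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:conductor}
Every linear functional $\xi$ on $S_{2m}$ has a conductor $E$, and the following hold.
\begin{enumerate}
\item $r(\xi)\le m+1$, and $r(\xi)=0$ only if $\xi=0$.
\item If $U$ annihilates $\xi$ and $\deg U+r(\xi)\le2m+1$, then $E$ divides $U$.
\item For each $r\ge1$, at most $2p^{2r}$ functionals have $r(\xi)=r$.
\end{enumerate}
\end{lemma}

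\subsection{The corruption bound}
We use the convention that the output of a classical protocol is determined by its transcript and the public randomness. The next lemma is a standard form of the corruption bound. Its proof is also in Appendix~\ref{app}.

\begin{lemma}\label{lem:corruption}
Let $\Omega$ be a finite set, and let $\Phi:\Omega\times\Omega\to\{0,1\}$ satisfy $\rho(\Phi^{-1}(1))\le0.01$. Let $W:\Omega\times\Omega\to[0,\infty)$ vanish on $\Phi^{-1}(0)$ and satisfy $\E_\rho W\le1.01$. Suppose that for some $\delta>0$ and all $A,B\subseteq\Omega$,
\[
\E_\rho[W\,\Ind_{A\times B}]\ge0.9\,\rho(A)\rho(B)-\delta.
\]
Then $\RC(\Phi)\ge\log\frac1\delta-2$.
\end{lemma}

\section{Concentration for a single constraint}\label{sec:one}

In this section we show that $\xi(\ip{f,g})$ is nearly uniform on the pieces of an arbitrary large rectangle, unless $\xi$ lines up with the residues that are fixed there.

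\subsection{Decomposing an arbitrary set}
For a nonzero form $D$, let $V_D=(D\cdot S_{m-\deg D})^{16}\subseteq V$. A \emph{$D$-cell} is a coset of $V_D$. Note that $V_{DE}\subseteq V_D\cap V_E$.

\begin{definition}[Flat set]
A nonempty set $A\subseteq V$ is \emph{$D$-flat} if it is contained in a $D$-cell $C$ and, for every nonzero form $E$ and every $DE$-cell $C'\subseteq C$,
\[
\frac{|A\cap C'|}{|C'|}\le p^{\deg E}\cdot\frac{|A|}{|C|}.
\]
\end{definition}

For instance, $V$ itself is $1$-flat.

\begin{lemma}\label{lem:decomp}
Let $\kappa>0$. Every $A\subseteq V$ is a disjoint union of a set of measure less than $p^{-\kappa}$ and sets $A_1,A_2,\dots$, where each $A_i$ is $D_i$-flat for some $D_i$ of degree at most $\kappa$.
\end{lemma}
\begin{proof}
If $\rho(A)<p^{-\kappa}$ there is nothing to prove. Otherwise, choose a nonzero form $D$ and a $D$-cell $C$ to maximize
\[
p^{-\deg D}\cdot\frac{|A\cap C|}{|C|}.
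\]
The pair $(1,V)$ has value at least $p^{-\kappa}$, and every pair with $\deg D>\kappa$ has value less than $p^{-\kappa}$. So the maximum is attained, and $\deg D\le\kappa$. Comparing $(D,C)$ with the pairs $(DE,C')$ shows that $A\cap C$ is $D$-flat. We remove $A\cap C$ from $A$ and repeat.
\end{proof}

\subsection{The bias of a bilinear constraint}
We need a version of Lindsey's lemma. Like the cap estimates of \cite{LMSY22}, it uses nothing about the distributions except a bound on their densities.

\begin{lemma}\label{lem:lindsey}
Let $b$ be a bilinear form on $V$ whose restriction to a product of subspaces $U\times U'$ has rank $k$. Let $C,C'$ be cosets of $U,U'$, and let $\nu,\nu'$ be probability densities relative to the uniform measures on $C,C'$. Then
\[
\Big|\E_{\bff\sim C,\ \bg\sim C'}\nu(\bff)\,\nu'(\bg)\,\chi(b(\bff,\bg))\Big|\le\sqrt{\|\nu\|_\infty\|\nu'\|_\infty}\cdot p^{-k/2}.
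\]
\end{lemma}
\begin{proof}
Write $\bff=f_0+\bm u$ and $\bg=g_0+\bm v$, with $\bm u\sim U$ and $\bm v\sim U'$ uniform. By bilinearity the expectation equals $\E\varphi(\bm u)\varphi'(\bm v)\chi(b(\bm u,\bm v))$, where $|\varphi(u)|=\nu(f_0+u)$ and $|\varphi'(v)|=\nu'(g_0+v)$. Thus $\E|\varphi|^2\le\|\nu\|_\infty$ and $\E|\varphi'|^2\le\|\nu'\|_\infty$.

Let $U_0=\{u\in U:b(u,U')=0\}$, which has codimension $k$ in $U$. By Cauchy--Schwarz in $\bm v$, the squared modulus of the expectation is at most
\[
\E|\varphi'|^2\cdot\E_{\bm u_1,\bm u_2\sim U}\varphi(\bm u_1)\overline{\varphi(\bm u_2)}\,\Ind[\bm u_1-\bm u_2\in U_0]\ \le\ \E|\varphi'|^2\cdot p^{-k}\,\E|\varphi|^2.
\]
The last step uses $|\varphi(u_1)\varphi(u_2)|\le\frac12(|\varphi(u_1)|^2+|\varphi(u_2)|^2)$.
\end{proof}

Given nonzero forms $D,D'$ of degree at most $m$, let $k_{D,D'}(\xi)$ be the rank of the bilinear form
\begin{equation}\label{eq:form}
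S_{m-\deg D}\times S_{m-\deg D'}\to\F_p,\qquad(u,v)\mapsto\xi(DD'uv).
\end{equation}

\begin{lemma}\label{lem:bias}
Let $A$ be $D$-flat and let $B$ be $D'$-flat, where $\deg D,\deg D'\le m$. For every linear functional $\xi$ on $S_{2m}$,
\[
\Big|\E_{\bff\sim A,\ \bg\sim B}\chi\big(\xi(\ip{\bff,\bg})\big)\Big|\le p^{\,r(\xi)-8k_{D,D'}(\xi)}.
\]
\end{lemma}
\begin{proof}
Let $E$ be a conductor of $\xi$, and put $b(f,g)=\xi(\ip{f,g})$. Since $E$ annihilates $\xi$, the value $b(f,g)$ is unchanged when $f$ or $g$ is translated by an element of $V_E$. So it depends only on the $DE$-cell of $f$ and the $D'E$-cell of $g$.

Take the density of $\bff$ relative to the $D$-cell containing $A$, and average it over each $DE$-cell to obtain a density $\nu$. Define $\nu'$ from $\bg$ in the same way. This averaging does not change the expectation, and flatness gives $\|\nu\|_\infty,\|\nu'\|_\infty\le p^{r(\xi)}$. The restriction of $b$ to $V_D\times V_{D'}$ is a direct sum of $16$ copies of \eqref{eq:form}, so it has rank $16k_{D,D'}(\xi)$. Now apply Lemma~\ref{lem:lindsey}.
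\end{proof}

\section{Concentration for intersections of constraints}\label{sec:many}

We now estimate the probability that $\ip{f,g}$ satisfies all of the constraints that define $L_\gamma$. This requires $\gamma$ to be in general position relative to the fixed residues.

\begin{definition}
Let $\Delta$ be a nonzero form, and let $Z$ be its set of roots. A reflection $\gamma$ \emph{separates} $\Delta$ if $Z\cap\gamma^iZ=\emptyset$ for $1\le i<h$. Equivalently, the sets $Z,\gamma Z,\dots,\gamma^{h-1}Z$ are pairwise disjoint.
\end{definition}

\begin{lemma}\label{lem:intersection}
Let $A$ be $D$-flat and let $B$ be $D'$-flat, where $\deg(DD')\le\frac m{2h}$. If $\gamma$ separates $DD'$, then
\[
\Big|\frac1\lambda\Pr_{\bff\sim A,\ \bg\sim B}\big[\ip{\bff,\bg}\in L_\gamma\big]-1\Big|\le\frac1{m^3}.
\]
\end{lemma}

We prove Lemma~\ref{lem:intersection} in Section~\ref{sec:rank}, and deduce Proposition~\ref{prop:sample} in Section~\ref{sec:random}.

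\subsection{Every constraint keeps half of its rank}\label{sec:rank}

\begin{lemma}\label{lem:rank}
Suppose that $\Delta=DD'$ has degree $K\le\frac m{2h}$ and that $\gamma$ separates $\Delta$. If $\xi$ vanishes on $L_\gamma$, then $k_{D,D'}(\xi)\ge r(\xi)/2$.
\end{lemma}
\begin{proof}
Let $E$ be a conductor of $\xi$, and write $r=r(\xi)$ and $k=k_{D,D'}(\xi)$.

\emph{Case 1: $r\ge2K$.} Consider the form $(u,v)\mapsto\xi(uv)$ on $S_m\times S_m$. A nonzero $u$ in its left kernel annihilates $\xi$. Since $m+r\le2m+1$, Lemma~\ref{lem:conductor} shows that $E$ divides $u$. So the left kernel lies in $E\cdot S_{m-r}$, and the form has rank at least $r$. The form \eqref{eq:form} is its restriction to subspaces of codimensions $\deg D$ and $\deg D'$. Hence $k\ge r-K\ge r/2$.

\emph{Case 2: $r<2K$.} In this case $hr<m$ and $r+K<3K\le m$. We first show that
\begin{equation}\label{eq:gcd}
\deg\gcd(E,\Delta)\le r/2.
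\end{equation}
For every $H\in S_{2m}$, the form $\sum_{i=0}^{h-1}H\circ\gamma^i$ lies in $L_\gamma$. Therefore
\[
\xi(H)=-\sum_{i=1}^{h-1}\xi(H\circ\gamma^i).
\]
Let $U=\prod_{i=1}^{h-1}E\circ\gamma^{-i}$. If $U$ divides $H$, then $E$ divides $H\circ\gamma^i$ for $1\le i<h$, and so $\xi(H)=0$. Thus $U$ annihilates $\xi$. As $\deg U+r=hr<m$, Lemma~\ref{lem:conductor} shows that $E$ divides $U$.

For a set $Y$ of projective points, let $e(Y)$ be the number of roots of $E$ in $Y$, counted with multiplicity. Let $Z$ be the set of roots of $\Delta$. Counting the roots of $E$ and of $U$ that lie in $Z$ gives
\[
e(Z)\le\sum_{i=1}^{h-1}e(\gamma^{-i}Z)\le r-e(Z),
\]
where the second inequality holds because the $h$ translates of $Z$ are disjoint. Since $\deg\gcd(E,\Delta)\le e(Z)$, this proves \eqref{eq:gcd}.

Now put $E^\circ=E/\gcd(E,\Delta)$, and let $u\ne0$ lie in the left kernel of \eqref{eq:form}. Then $\Delta u$ has degree $m+\deg D'$ and annihilates $\xi$. Since $m+\deg D'+r\le2m$, Lemma~\ref{lem:conductor} shows that $E$ divides $\Delta u$, and hence that $E^\circ$ divides $u$. Because $\deg D+\deg E^\circ\le m$, the multiples of $E^\circ$ have codimension $\deg E^\circ$ in $S_{m-\deg D}$. So $k\ge\deg E^\circ\ge r/2$.
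\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:intersection}]
Let $L_\gamma^\perp$ be the set of linear functionals that vanish on $L_\gamma$. It has $1/\lambda$ elements, and $\Ind[F\in L_\gamma]=\lambda\sum_{\xi\in L_\gamma^\perp}\chi(\xi(F))$. Hence
\[
\frac1\lambda\Pr\big[\ip{\bff,\bg}\in L_\gamma\big]-1=\sum_{\xi\in L_\gamma^\perp\setminus\{0\}}\E\chi\big(\xi(\ip{\bff,\bg})\big).
\]
By Lemmas~\ref{lem:bias} and~\ref{lem:rank}, the term indexed by $\xi$ has modulus at most $p^{-3r(\xi)}$. By Lemma~\ref{lem:conductor}, the sum has modulus at most
\[
\sum_{r\ge1}2p^{2r}\cdot p^{-3r}=\frac2{p-1}\le\frac1{m^3}.\qedhere
\]
\end{proof}

Every reflection separates the constant form $1$, and there are at most $p^4$ reflections. Taking $A=B=V$ in Lemma~\ref{lem:intersection} therefore gives, for uniform $\bff,\bg\in V$ and every reflection $\gamma$,
\begin{equation}\label{eq:whole}
\Pr\big[\ip{\bff,\bg}\in L_\gamma\big]\le(1+m^{-3})\lambda
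\qquad\text{and}\qquad
\Pr\big[\Refl_{m,h}(\bff,\bg)=1\big]\le2p^{4-m}.
\end{equation}

\subsection{A random reflection is in general position}\label{sec:random}
For $s\in\F_p$, let $z_s$ be the linear form $X-sY$. For distinct $s,t\in\F_p$, let $\gamma_{s,t}$ be the reflection determined by $z_s\circ\gamma_{s,t}=\zeta z_s$ and $z_t\circ\gamma_{s,t}=z_t$. We set $\bgam=\gamma_{\bm s,\bm t}$, where $(\bm s,\bm t)$ is a uniformly random pair of distinct elements of $\F_p$.

\begin{lemma}\label{lem:separate}
If $\deg\Delta\le\frac m{2h}$, then $\bgam$ separates $\Delta$ with probability at least $1-\frac1{8m}$.
\end{lemma}
\begin{proof}
Fix $1\le i<h$ and two roots of $\Delta$, possibly equal, represented by nonzero vectors $P,P'\in\overline{\F}_p^{\,2}$. If $\gamma_{s,t}^iP$ is proportional to $P'$, then
\[
\zeta^iz_s(P)z_t(P')-z_t(P)z_s(P')=0.
\]
The left side is a polynomial of degree at most $2$ in $(s,t)$. It is not the zero polynomial, since substituting $t=s$ gives $(\zeta^i-1)z_s(P)z_s(P')$. So it vanishes on at most $2p$ of the $p(p-1)$ pairs. By a union bound over $i,P,P'$, the probability that $\bgam$ fails to separate $\Delta$ is at most
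\[
h\cdot\Big(\frac m{2h}\Big)^2\cdot\frac2{p-1}\le\frac1{2h^2m}\le\frac1{8m}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sample}]
Apply Lemma~\ref{lem:decomp} with $\kappa=\frac m{4h}$ to $A$ and to $B$. We obtain $D_i$-flat sets $A_i$ and $D_j'$-flat sets $B_j$, none of which depend on $\bgam$. For each pair $i,j$ we have $\deg(D_iD_j')\le\frac m{2h}$. Lemmas~\ref{lem:intersection} and~\ref{lem:separate} give
\[
\Pr\big[\ip{\bff,\bg}\in L_{\bgam}\ \big|\ \bff\in A_i,\ \bg\in B_j\big]\ge\Big(1-\frac1{8m}\Big)\Big(1-\frac1{m^3}\Big)\lambda\ge\Big(1-\frac1m\Big)\lambda.
\]
Multiply by $\rho(A_i)\rho(B_j)$ and sum, using $\sum_{i,j}\rho(A_i)\rho(B_j)\ge\rho(A)\rho(B)-2p^{-\kappa}$.
\end{proof}

\section{The quantum protocol}\label{sec:quantum}

\begin{lemma}\label{lem:quantum}
The function $\Refl_{m,h}$ has a two-message quantum protocol of cost $O(\log^2m/\log h)$ which errs with probability at most $1/p$ on every input.
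\end{lemma}
\begin{proof}
Let $F=\ip{f,g}$ and $\ell=\lceil12\log p/\log h\rceil$.

\emph{Communication.} Alice prepares $\frac1p\sum_{v\in\F_p^2}\ket v\ket{f(v)}$, where $f(v)\in\F_p^{16}$, and sends it to Bob. He appends a register, applies
\[
\ket v\ket a\ket0\mapsto\ket v\ket a\ket{a_1g_1(v)+\dots+a_{16}g_{16}(v)},
\]
and returns all three registers. Alice subtracts $f(v)$ from the middle register, which leaves that register in the state $\ket0$. She now holds
\[
\ket\psi=\frac1p\sum_{v\in\F_p^2}\ket v\ket{F(v)}.
\]
The players do this $\ell$ times in parallel, so that Alice holds $\Psi=\psi^{\otimes\ell}$. The total cost is $O(\ell\log p)=O(\log^2m/\log h)$.

\emph{Measurement.} For a reflection $\gamma$, let $U_\gamma$ be the unitary $\ket v\ket z\mapsto\ket{\gamma v}\ket z$. Since $U_\gamma^h=I$, the operator $P_\gamma=\frac1h\sum_{i=0}^{h-1}U_\gamma^i$ is an orthogonal projector. Moreover,
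\begin{equation}\label{eq:overlap}
\langle\psi|P_\gamma|\psi\rangle=\frac1h\sum_{i=0}^{h-1}\Pr_{\bm v\sim\F_p^2}\big[F(\gamma^i\bm v)=F(\bm v)\big].
\end{equation}
Let $\Lambda=\sum_\gamma P_\gamma^{\otimes\ell}$, where the sum is over all reflections. Let $\Pi$ project onto the span of the eigenvectors of $\Lambda$ with eigenvalue at least $1/p$. Alice measures $\{\Pi,I-\Pi\}$ and outputs $1$ on the first outcome.

\emph{Inputs with value $1$.} If $F\circ\gamma=F$, then $P_\gamma^{\otimes\ell}\Psi=\Psi$, and so $\Lambda\succeq|\Psi\rangle\langle\Psi|$. The vector $\varphi=(I-\Pi)\Psi$ satisfies
\[
\|\varphi\|^4=|\langle\Psi|\varphi\rangle|^2\le\langle\varphi|\Lambda|\varphi\rangle\le\|\varphi\|^2/p.
\]
So the error probability $\|\varphi\|^2$ is at most $1/p$.

\emph{Inputs with value $0$.} Fix a reflection $\gamma$. Since $h$ is prime, $\gamma$ is a power of $\gamma^i$ for each $1\le i<h$, and therefore $F\circ\gamma^i\ne F$. By \eqref{eq:overlap} and the Schwartz--Zippel lemma,
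\[
\langle\psi|P_\gamma|\psi\rangle\le\frac1h+\frac{2m}p\le\frac1h\Big(1+\frac2{m^2}\Big)\le h^{-1/2}.
\]
As $\Pi\preceq p\Lambda$, the error probability is at most $p\cdot p^4\cdot h^{-\ell/2}\le1/p$.
\end{proof}

\section{Communication bounds}\label{sec:bounds}

We now combine these ingredients. Define $w:V\times V\to[0,\infty)$ by
\[
w(f,g)=\frac1\lambda\Pr_{\bgam}\big[\ip{f,g}\in L_{\bgam}\big].
\]
This function vanishes whenever $\Refl_{m,h}(f,g)=0$, and $\E_\rho w\le1+m^{-3}$ by \eqref{eq:whole}. With $\kappa=\frac m{4h}$, Proposition~\ref{prop:sample} says that
\begin{equation}\label{eq:w}
\E_{\bff,\bg\sim\rho}\big[w(\bff,\bg)\,u(\bff)\,u'(\bg)\big]\ge\Big(1-\frac1m\Big)\E_\rho u\cdot\E_\rho u'-2p^{-\kappa}
\end{equation}
for all indicator functions $u,u'$. By averaging over level sets, \eqref{eq:w} holds for all $u,u':V\to[0,1]$.

\subsection{The explicit functions}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:log}]
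By \eqref{eq:whole} and \eqref{eq:w}, Lemma~\ref{lem:corruption} applies with $W=w$ and $\delta=2p^{-\kappa}$. It gives
\begin{equation}\label{eq:lower}
\RC(\Refl_{m,h})\ge\frac{m\log p}{4h}-3.
\end{equation}
Encode an element of $V$ by $16(m+1)$ blocks of $\lceil\log p\rceil$ bits, each read as an integer modulo $p$. Every bit string then encodes an element of $V$, so we obtain a total function on strings of length $\Theta(m\log m)$. The implied constants do not depend on $h$. Given $n$, take $m=\lfloor cn/\log n\rfloor$ for a small absolute constant $c>0$. The encoding then fits in $n$ bits, any remaining bits are ignored, and $m\log p=\Theta(n)$.

For Theorem~\ref{thm:main}, take $h=2$. Then \eqref{eq:lower} is $\Omega(n)$, and Lemma~\ref{lem:quantum} gives quantum cost $O(\log^2n)$.

For Theorem~\ref{thm:log}, take a prime $h\in[m^\varepsilon/2,m^\varepsilon]$. Then \eqref{eq:lower} is $\Omega(n^{1-\varepsilon})$, and Lemma~\ref{lem:quantum} gives quantum cost $O(\varepsilon^{-1}\log n)$.
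\end{proof}

\subsection{The optimal leading constant}

In this subsection $h=2$, so $\kappa=m/8$. Given $n$ and $\varepsilon\in[n^{-1/2},\frac12]$, take $m=\lfloor c\varepsilon n/\log n\rfloor$, where the absolute constant $c>0$ is small enough that $M:=|V|\le2^{\varepsilon n/2}$. Since $\varepsilon n\ge\sqrt n$, we have $\log m=\Theta(\log n)$ and $m\log p=\Theta(\varepsilon n)$. Set
\[
\eta=\frac1{100},\qquad\beta=p^{-\kappa/3},\qquad T=\Big\lceil\frac{4n}{\eta\log(1/\beta)}\Big\rceil=O(1/\varepsilon).
\]

\begin{lemma}\label{lem:condenser}
For $n$ large, there are maps $\phi_1,\dots,\phi_T:\{0,1\}^n\to V$ with the following properties.
\begin{enumerate}
\item Every fiber of every $\phi_i$ has at most $1.001\cdot2^n/M$ elements.
\item For all $Y_1,\dots,Y_T\subseteq V$ of measure at most $\beta$, there are fewer than $MT$ strings $x$ such that $\phi_i(x)\in Y_i$ for at least $\eta T$ indices $i$.
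\end{enumerate}
\end{lemma}
\begin{proof}
Choose all of the values $\phi_i(x)$ independently and uniformly. Each of the $MT$ fibers has expected size $2^n/M\ge2^{3n/4}$. So the first property holds with probability $1-o(1)$, by the Chernoff bound.

Now fix $Y_1,\dots,Y_T$. A given $x$ has $\phi_i(x)\in Y_i$ for at least $\eta T$ indices with probability at most
\[
2^T\beta^{\eta T}\le\beta^{\eta T/2}\le2^{-2n},
\]
and these events are independent for different $x$. The probability that at least $MT$ of them occur is at most $2^{nMT}\cdot2^{-2nMT}$. There are at most $2^{MT}$ choices of $Y_1,\dots,Y_T$, so the second property also holds with probability $1-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Fix maps as in Lemma~\ref{lem:condenser}, and define
\[
\Phi(x,y)=\bigvee_{i=1}^T\Refl_{m,2}(\phi_i(x),\phi_i(y)),\qquad
W(x,y)=\frac1T\sum_{i=1}^Tw(\phi_i(x),\phi_i(y)).
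\]
The quantum players run the protocol of Lemma~\ref{lem:quantum} on all $T$ instances in parallel. This uses two messages and $O(\varepsilon^{-1}\log^2n)$ qubits. The error probability is at most $T/p$, which is $o(1)$ because $T=O(\sqrt n)$ and $p>m^3$.

For the lower bound we check the hypotheses of Lemma~\ref{lem:corruption}. The function $W$ vanishes on $\Phi^{-1}(0)$. By \eqref{eq:whole} and the bound on the fibers,
\[
\E_\rho W\le1.001^2(1+m^{-3})\le1.01,\qquad\rho(\Phi^{-1}(1))\le1.001^2\cdot2Tp^{4-m}\le0.01.
\]
Let $\delta=MT/(\eta2^n)$, and let $A,B\subseteq\{0,1\}^n$. If either set has measure less than $\delta$, the inequality required by Lemma~\ref{lem:corruption} is trivial. So suppose that $|A|,|B|\ge MT/\eta$.

Let $\bm x$ be uniform in $A$, and let $\nu_i$ be the density of $\phi_i(\bm x)$ relative to $\rho$. The set $Y_i=\{\nu_i>1/\beta\}$ has measure at most $\beta$. Put $a_i=\Pr[\phi_i(\bm x)\in Y_i]$. The second property in Lemma~\ref{lem:condenser} gives
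\[
\frac1T\sum_{i=1}^Ta_i\le\frac{MT}{|A|}+\eta\le2\eta.
\]
The function $u_i=\beta\nu_i\Ind_{V\setminus Y_i}$ takes values in $[0,1]$ and has mean $\beta(1-a_i)$. Define $a_i'$ and $u_i'$ from $B$ in the same way. Since $w\ge0$, inequality \eqref{eq:w} gives
\begin{align*}
\E[W\mid A\times B]
&\ge\frac1{\beta^2T}\sum_{i=1}^T\E_{\bff,\bg\sim\rho}\big[w(\bff,\bg)\,u_i(\bff)\,u_i'(\bg)\big]\\
&\ge\Big(1-\frac1m\Big)\frac1T\sum_{i=1}^T(1-a_i)(1-a_i')-\frac{2p^{-\kappa}}{\beta^2}\\
&\ge\Big(1-\frac1m\Big)(1-4\eta)-2\beta\ \ge\ 0.9.
\end{align*}
Lemma~\ref{lem:corruption} now yields
\[
\RC(\Phi)\ge n-\log(MT/\eta)-2\ge n-\frac{\varepsilon n}2-O(\log n)\ge(1-\varepsilon)n,
\]
where the last step uses $\varepsilon n\ge\sqrt n$.
\end{proof}

\appendix
\section{Proofs of the preliminary lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:conductor}]
(1) For $U\in S_{m+1}$, the condition $\xi(U\cdot S_{m-1})=0$ consists of $m$ homogeneous linear equations in $m+2$ unknowns. So $\xi$ has an annihilator of degree $m+1$. A nonzero constant annihilates only the zero functional.

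(2) We first note that if $P,Q$ are coprime nonzero forms of degrees $a,b$, and $d\ge\max(a+b-1,0)$, then
\begin{equation}\label{eq:crt}
P\cdot S_{d-a}+Q\cdot S_{d-b}=S_d.
\end{equation}
Indeed, the two summands intersect in $PQ\cdot S_{d-a-b}$, so their sum has dimension
\[
(d-a+1)+(d-b+1)-(d-a-b+1)=d+1.
\]
Now write $r=\deg E$ and $j=\deg U$, and let $G=\gcd(E,U)$ have degree $e$. Since $r+j\le2m+1$, we may apply \eqref{eq:crt} to $E/G$ and $U/G$ with $d=2m-e$. Multiplying by $G$ gives
\[
E\cdot S_{2m-r}+U\cdot S_{2m-j}=G\cdot S_{2m-e}.
\]
Thus $G$ annihilates $\xi$. By the minimality of $r$ we have $e=r$, so $E$ divides $U$.

(3) By (1) we may assume $r\le m+1$. Up to scalars, there are $(p^{r+1}-1)/(p-1)\le2p^r$ nonzero forms $E$ of degree $r$. Each annihilates exactly $p^r$ functionals, because $E\cdot S_{2m-r}$ has codimension $r$ in $S_{2m}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:corruption}]
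Consider a protocol for $\Phi$ with cost $c$ and error probability at most $\frac13$. Let $\bm Z$ be the set of inputs on which it outputs $0$, which depends on the random coins. For each outcome of the coins, $\bm Z$ is a disjoint union of at most $2^c$ rectangles. Hence
\[
\E_\rho[W\,\Ind_{\bm Z}]\ge0.9\,\rho(\bm Z)-2^c\delta.
\]
We average this inequality over the coins. Since $W$ is supported on $\Phi^{-1}(1)$, the left side has mean at most $1.01/3$. The mean of $\rho(\bm Z)$ is at least $\frac23\cdot0.99=0.66$. Therefore $2^c\delta\ge0.594-1.01/3>\frac14$.
\end{proof}

\end{document}
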